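\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\bigskip\noindent\textsc{#1}\par\nopagebreak\medskip}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\pf}{\noindent\emph{Proof.}\ }
\newcommand{\fin}{\hfill$\blacksquare$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{3}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\LARGE\textsc{global attractors without equilibria}}\\[8pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It is shown that every infinite-dimensional Banach space, and also its closed unit ball, carries a $C^{0}$ semiflow with no equilibrium and no periodic orbit, although a compact invariant set of dimension at most three attracts the whole space uniformly (Theorem 1). The time one map answers in the negative a question of asymptotic fixed point theory: must a continuous map with a compact global attractor have a fixed point? In Hilbert space the measure of noncompactness of the iterated images can be made to decay at any prescribed rate (Theorem 2). Both results come from a realization theorem (Theorem 3), in which the phase space consists of approximate half-orbits trapped in shrinking neighbourhoods of a given compact flow.

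\medskip
\noindent\emph{keywords:} $C^{0}$ semiflows, global attractors, asymptotic fixed point theory, measure of noncompactness, absolute retracts, trapped half-orbits.
\end{abstract}

\noindent\textsc{contents.}\\
1. Introduction.\\
2. Definitions and basic results.\\
3. Presentation of the main result. Corollaries.\\
4. Approximate orbits and bridges.\\
5. Lemmas.\\
6. The main theorem.\\
7. An aperiodic flow with bridges.\\
8. Proof of Lemma 5.

\sect{1. introduction.}

A semiflow on $\R^{n}$ with a compact global attractor has an equilibrium, and a continuous self-map of $\R^{n}$ with such an attractor has a fixed point. Asymptotic fixed point theory seeks the same conclusion for a continuous self-map $f$ of a Banach space, or of a closed bounded convex subset of one. When $f$ has a compact global attractor, a fixed point is known to exist in each of the following cases:

\noindent I.\quad $f$ is completely continuous (Browder \cite{Br}, Horn \cite{Ho});

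\noindent II.\quad $f$ is condensing (Nussbaum \cite{Nu}, Hale and Lopes \cite{HL});

\noindent III.\quad $\dist(f(x),Q)\le c\,\dist(x,Q)$ for all $x$, for some compact $Q$ and some $c<1$ (Frum-Ketkov \cite{FK}, Nussbaum \cite{Nu});

\noindent IV.\quad $f$ is $C^{1}$ near the attractor, and the derivative of an iterate is a strict set contraction there (Mallet-Paret and Nussbaum \cite{MN}).

Each of these cases adds a hypothesis on the map to the purely dynamical assumption that an attractor exists. Whether that assumption suffices by itself has been a question of the theory since the work of the early 1970s; see \cite{Nu,HL} and the accounts in \cite{Ha,MN,St}.

\begin{quote}
\emph{Must a continuous self-map of a Banach space, or of its closed unit ball, which has a compact global attractor, have a fixed point? Must a semiflow with such an attractor have an equilibrium?}
\end{quote}

We know of no earlier answer. The classical fixed point free maps of the ball \cite{Kl} show only that Schauder's theorem needs some compactness. On the other hand, a global attractor has the shape of the phase space \cite{KR}, here that of a point, and so it has the Euler characteristic which in finite dimension forces an equilibrium.

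We prove that the answer to both questions is negative in every infinite-dimensional Banach space. The attraction in our example is of the strongest kind, and periodic points are missing as well as fixed ones:

\medskip
\noindent\emph{There is a $C^{0}$ semiflow $\theta$ and a compact invariant set $A$ such that every neighbourhood of $A$ contains the image under $\theta_{t}$ of the whole space for all large $t$, while $\theta_{t}(x)\ne x$ for all $x$ and all $t>0$.}
\medskip

Our construction bears some resemblance to the way Teixeira \cite{Te}, following Ura, Kimura and Bhatia, studies a flow near a compact invariant set $K$ of a locally compact space. Attraction is decided there by the half-orbits that stay trapped near $K$, and invariant objects are obtained as limits of trapped segments and of nested compact sets \cite[Lemmas 1, 3 and 11]{Te}. Here only the flow on $K$ is given. We prescribe a nested sequence of tolerances, and take as \emph{points of a new phase space} the approximate half-orbits that are trapped within each tolerance from a prescribed time on. A limit argument of the same kind makes $K$ the attractor of the time shift. The main work is to select a shift invariant family of these half-orbits which is an absolute retract. This family is not locally compact, and so no Lefschetz theorem applies to it.

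Several ideas are borrowed. Time shifts on spaces of curves go back to Bebutov, and are used for trajectory attractors in \cite{CV}. Acyclic continua without the fixed point property are due to Borsuk \cite{Bo}. Towers of degree zero maps of $\Sp$ commuting with a finite cyclic action are due to Conner and Floyd \cite{CF}; our attractor comes from an approximate version of such a tower for the Hopf flow, with periods growing as in the method of Anosov and Katok \cite{AK}. The passage from absolute retracts to Banach spaces is Toru\'nczyk's \cite{To}.

One well known problem is \emph{not} settled here: whether $f$ must have a fixed point when some iterate $f^{n}$ has relatively compact image \cite{Nu,St}. Theorem 2 shows that this hypothesis cannot be relaxed to any rate of approach to compactness. Our examples are only claimed to be continuous.

Section 2 fixes the terminology and lists the results quoted. The main results and their corollaries are presented in section 3. Approximate orbits, and the property of \emph{having bridges}, are introduced in section 4. The lemmas of section 5 lead to the realization theorem of section 6. Section 7 constructs a flow with bridges and without periodic points, which completes the proofs of Theorems 1 and 2. It uses one lemma on maps of $\Sp$, proved in section 8.

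\sect{2. definitions and basic results.}

A ($C^{0}$) \emph{semiflow} on a metric space $M$ is a continuous map $\theta:[0,\infty)\times M\to M$ with $\theta_{0}=\mathrm{id}$ and $\theta_{s+t}=\theta_{s}\circ\theta_{t}$. A \emph{flow} is defined in the same way, with time in $\R$. A point $x$ is \emph{periodic} if $\theta_{t}(x)=x$ for some $t>0$. Thus equilibria count as periodic points.

\head{Definition.} A nonvoid compact set $A\subset M$ is a \emph{strong global attractor} of $\theta$ if

$\bullet$\quad $\theta_{t}(A)=A$ for all $t\ge0$;

$\bullet$\quad for every neighbourhood $U$ of $A$ there is a $t_{0}$ with $\theta_{t}(M)\subset U$ for all $t\ge t_{0}$.

\noindent For a continuous map $f:M\to M$ the same definition is used, with $f^{n}$ in place of $\theta_{t}$.

This notion depends only on the topology of $M$. Such a set $A$ is Lyapunov stable and attracts all bounded sets, so it is the global attractor in the sense of \cite{Ha}. It contains every periodic point, since a periodic point belongs to $\theta_{t}(M)$ for arbitrarily large $t$.

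The \emph{measure of noncompactness} $\alpha(B)$ of a bounded set $B$ is the infimum of the $d>0$ such that $B$ is covered by finitely many sets of diameter at most $d$. A metrizable space $E$ is an \emph{absolute retract} if and only if every continuous map into $E$, defined on a closed subset of a metric space, extends continuously to that space. We write $\approx$ for ``is homeomorphic to''.

The following classical results will be used.

\head{Dugundji's Theorem} \cite{Du}. \emph{A continuous map from a closed subset of a metric space into a locally convex space has a continuous extension to the whole space.}

\head{Toru\'nczyk's Theorem} \cite{To}. \emph{If $E$ is a separable, completely metrizable absolute retract, then $E\times\ell^{2}\approx\ell^{2}$.}

\head{Topology of Banach spaces} (see \cite{BP}). \emph{Let $X$ be an infinite-dimensional Banach space. If $X$ is separable, then $X\approx\ell^{2}$ (Kadec). For every closed subspace $X_{0}$ we have $X\approx X_{0}\times X/X_{0}$ (Bartle and Graves). The closed unit ball of $X$ is homeomorphic to $X$ (Klee, Bessaga).}

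\sect{3. presentation of the main result. corollaries.}

\head{Theorem 1.} \emph{Let $M$ be an infinite-dimensional Banach space, or the closed unit ball of such a space. There is a $C^{0}$ semiflow $\theta$ on $M$ such that:}

\noindent I.\quad \emph{$\theta$ has a strong global attractor, which is a continuum of covering dimension at most $3$;}

\noindent II.\quad \emph{$\theta$ has no equilibrium and no periodic orbit.}

\head{Theorem 2.} \emph{Let $(r_{n})_{n\ge1}$ be any sequence of positive numbers. There are a continuous map $f$ of $\ell^{2}$ into its unit ball, and a compact set $Q\subset\ell^{2}$, such that:}

\noindent I.\quad \emph{$f$ has a strong global attractor, and $\dist(f^{n}(x),Q)\le r_{n}$ for all $x\in\ell^{2}$ and $n\ge1$;}

\noindent II.\quad \emph{$f$ has no periodic point.}

\medskip
Both theorems are proved at the end of section 7. In Theorem 2 we have $\alpha(f^{n}(\ell^{2}))\le2r_{n}$. Hence the contraction of the distance to $Q$ at each step, in case III of the introduction, cannot be replaced by a decay of that distance along the iterates, however fast.

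\head{Corollary 1.} \emph{The closed unit ball $B$ of every infinite-dimensional Banach space has a continuous self-map $f$, without periodic points, such that $\alpha(f^{n}(B))\to0$.}

\pf Take $f=\theta_{1}$ in Theorem 1. Given $\epsilon>0$, for large $n$ the set $f^{n}(B)$ lies in the $\epsilon$-neighbourhood of a compact set, and so $\alpha(f^{n}(B))\le2\epsilon$. \fin

\head{Corollary 2.} \emph{A Banach space $X$ is finite-dimensional if and only if every semiflow on $X$ with a strong global attractor has an equilibrium.}

\pf One implication is Theorem 1. For the other we use Browder's theorem \cite{Br}: a completely continuous self-map of a Banach space, some iterate of which has bounded image, has a fixed point. If $\dim X<\infty$ it applies to every $\theta_{t}$ with $t>0$. The fixed point sets of the maps $\theta_{2^{-n}}$ are then nonvoid, nested, closed subsets of the attractor. A common point of them is an equilibrium. \fin

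\sect{4. approximate orbits and bridges.}

\emph{In sections 4 to 6, $H$ is a separable Banach space, $K\subset H$ is a nonvoid compact set and $\phi$ is a flow on $K$.} No dynamics is given on $H\setminus K$. A \emph{path} is a continuous map from an interval into $H$. An \emph{orbit} is a path of the form $t\mapsto\phi_{t}(k)$, with $k\in K$.

\head{4.1 Approximate orbits.} If $[t,t+1]$ lies in the domain of a path $y$, the \emph{defect} of $y$ at time $t$ is
\[
D(y,t):=\min_{k\in K}\ \max_{0\le s\le1}\|y(t+s)-\phi_{s}(k)\| .
\]
It is continuous in $t$, and $1$-Lipschitz in $y$ for the uniform norm on $[t,t+1]$. We call $y$ an \emph{$\epsilon$-orbit} on an interval $I$ if $D(y,t)<\epsilon$ whenever $[t,t+1]\subset I$. For compact $I$, the $\epsilon$-orbits form an open subset of $C(I,H)$.

\head{4.2 Bridges.} We say that $(K,\phi)$ \emph{has bridges} if, for every $\epsilon>0$ and every sufficiently large integer $T$, there is a continuous map $b:K\times K\to C([0,T],H)$ such that, for all $k,k'\in K$,

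$\bullet$\quad $b(k,k')$ is an $\epsilon$-orbit;

$\bullet$\quad $b(k,k')(t)=\phi_{t}(k)$ on $[0,1]$, and $b(k,k')(t)=\phi_{t}(k')$ on $[T-1,T]$;

$\bullet$\quad $b(k,k)(t)=\phi_{t}(k)$ on $[0,T]$.

\noindent Thus one can pass from any orbit to any other with arbitrarily small errors, by a rule that is continuous in the two orbits and does nothing when they coincide.

\sect{5. lemmas.}

The first lemma is the limit argument for trapped segments.

\head{Lemma 1.} \emph{For every integer $T\ge1$ and every $\eta>0$ there is a $\delta>0$ such that each $\delta$-orbit on $[0,T]$ is uniformly within $\eta$ of an orbit.}

\pf Otherwise there are $\delta_{n}$-orbits $y_{n}$, with $\delta_{n}\to0$, at distance at least $\eta$ from all orbits. For $i=0,\dots,T-1$ choose $k_{n,i}\in K$ with $\|y_{n}(i+s)-\phi_{s}(k_{n,i})\|<\delta_{n}$ for $0\le s\le1$. Passing to a subsequence, $k_{n,i}\to k_{i}$ for each $i$. Then $y_{n}(i+s)\to\phi_{s}(k_{i})$ uniformly in $s$. Comparing the limits at integer times gives $k_{i+1}=\phi_{1}(k_{i})$. So $y_{n}$ converges uniformly to the orbit of $k_{0}$, a contradiction. \fin

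\medskip
\emph{In Lemmas 2 to 4 we assume that $(K,\phi)$ has bridges.} We first extend bridges from orbits to arbitrary paths.

\head{Lemma 2.} \emph{Let $\epsilon>0$, let $T\ge3$ be a sufficiently large integer, and put $Z:=C([0,T],H)$. There are $\delta>0$ and a continuous map $\beta:Z\times Z\to Z$ such that:}

\noindent a)\quad \emph{$\beta(u,w)=u$ on $[0,1]$, and $\beta(u,w)=w$ on $[T-1,T]$;}

\noindent b)\quad \emph{$\beta(u,u)=u$;}

\noindent c)\quad \emph{if $u$ and $w$ are $\delta$-orbits, then $\beta(u,w)$ is an $\epsilon$-orbit.}

\pf Let $b$ be as in 4.2. Let $Z_{0}\subset Z$ be the compact set of orbits, and $Z_{1}\subset Z$ the closed subspace of paths vanishing on $[0,1]\cup[T-1,T]$. Fix a continuous $\chi:[0,T]\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[T-1,T]$. For $u,w\in Z_{0}$ put
\[
c(u,w):=b(u(0),w(0))-(1-\chi)u-\chi w\ \in Z_{1}.
\]
Since $c(u,u)=0$, we may extend $c$ continuously by $0$ to the diagonal of $Z\times Z$. By Dugundji's Theorem it extends further to a continuous map $c:Z\times Z\to Z_{1}$. Then
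\[
\beta(u,w):=(1-\chi)u+\chi w+c(u,w)
\]
satisfies a) and b). The pairs that $\beta$ sends to $\epsilon$-orbits form an open set containing the compact set $Z_{0}\times Z_{0}$, hence containing a uniform neighbourhood of it. Lemma 1 now gives c). \fin

\medskip
Starting from $\epsilon_{1}:=1$, Lemma 2 gives recursively integers $3\le T_{1}\le T_{2}\le\cdots$, maps $\beta_{j}$ and numbers $0<\epsilon_{j+1}<\epsilon_{j}/2$, such that $\beta_{j}$ satisfies a) and b) with $T=T_{j}$, and
\begin{equation}\label{loss}
\beta_{j}\ \text{ sends pairs of $\epsilon_{j+1}$-orbits to $\epsilon_{j}$-orbits.}
\end{equation}
After a translation of time, $\beta_{j}$ can be applied on any interval of length $T_{j}$. Put
\[
N_{1}:=0,\qquad N_{j+1}:=N_{j}+T_{j},\qquad I_{j}:=[N_{j},N_{j+1}].
\]
Let $\CC:=C([0,\infty),H)$, with the topology of uniform convergence on compact intervals. It is a separable Fr\'echet space. The shift $(\sigma_{s}y)(t):=y(t+s)$ is a semiflow on $\CC$, and $D(\sigma_{s}y,t)=D(y,t+s)$.

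\head{Definitions.} A path $y\in\CC$ is

$\bullet$\quad \emph{on schedule up to $\Lambda$} if $D(y,t)<\epsilon_{i}$ whenever $N_{i}\le t\le\Lambda$;

$\bullet$\quad \emph{ahead at $j$} if $D(y,t)<\epsilon_{j+1}$ for all $t\in I_{j}$.

\noindent Let $V_{j}$ be the set of paths that are on schedule up to $N_{j+3}$ and ahead at $j$. It is open in $\CC$, being defined by finitely many strict inequalities on compact time intervals. Our phase space will be
\[
E:=\{y\in\CC:\ y\in V_{j}\ \text{for infinitely many }j\}.
\]
So $E$ consists of the paths that are on schedule for all time, and ahead infinitely often. Every orbit belongs to $E$. Fix $k_{0}\in K$ and let $o(t):=\phi_{t}(k_{0})$.

By (\ref{loss}), a bridge costs one level of precision. It can be paid for where a path is ahead. It can also be paid for by sliding the path to the left, which brings its later and more precise part forward. The next two lemmas combine these possibilities.

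\head{Lemma 3.} \emph{For each $j\ge1$ there is a continuous map $W_{j}:\CC\times[0,\infty]\to\CC$ with the following properties, where $S_{j}:=N_{j+2}+T_{j+1}$.}

\noindent a)\quad \emph{$W_{j}(y,\infty)=o$.}

\noindent b)\quad \emph{If $s\le T_{j}$, then $W_{j}(y,s)=\sigma_{s}y$ on $[0,N_{j+1}]$.}

\noindent c)\quad \emph{Let $y$ be on schedule up to $N_{j+3}$. Let $i\le j+1$ and $a\ge0$, and suppose that $D(y,t)<\epsilon_{i}$ for $a\le t\le N_{j+2}$. Then}
\[
D(W_{j}(y,s),t)<\epsilon_{i}\qquad\text{\emph{whenever}}\quad t+\min(s,S_{j})\ge a .
\]

\pf Let $o_{j}(t):=\phi_{t-S_{j}}(k_{0})$, and define
\[
y^{[j]}:=\begin{cases}
y&\text{on }[0,N_{j+2}],\\
\beta_{j+1}(y,o_{j})&\text{on }[N_{j+2},S_{j}],\\
o_{j}&\text{on }[S_{j},\infty),
\end{cases}
\qquad\qquad W_{j}(y,s):=\sigma_{\min(s,S_{j})}\,y^{[j]} .
\]
By Lemma 2.a), $y^{[j]}$ is a path, equal to $y$ on $[0,N_{j+2}+1]$ and to $o_{j}$ on $[S_{j}-1,\infty)$. The map $W_{j}$ is continuous and satisfies a). Property b) follows from $N_{j+1}+T_{j}\le N_{j+2}$.

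For c), note that $S_{j}\le N_{j+3}$. Hence $y$ is an $\epsilon_{j+2}$-orbit on $[N_{j+2},S_{j}]$, and by (\ref{loss}) $y^{[j]}$ is an $\epsilon_{j+1}$-orbit there. Therefore $D(y^{[j]},t)<\epsilon_{j+1}\le\epsilon_{i}$ for all $t\ge N_{j+2}$. For $t\le N_{j+2}$ we have $D(y^{[j]},t)=D(y,t)$. So $D(y^{[j]},t)<\epsilon_{i}$ for all $t\ge a$, and c) follows by shifting. \fin

\medskip
Let $\Omega$ be the set of sequences $\lambda=(\lambda_{0},\lambda_{1},\dots)$ in $[0,\infty]$, with the product topology.

\head{Lemma 4.} \emph{There is a continuous map $\Phi:\CC\times\Omega\to\CC$ such that:}

\noindent a)\quad \emph{$\Phi(y,0)=y$ for all $y$;}

\noindent b)\quad \emph{$\Phi(y,\lambda)\in E$, provided that some $\lambda_{j}$ equals $\infty$, and that $y\in V_{j}$ for every $j\ge1$ with $\lambda_{j}>0$.}

\pf For $j\ge1$ put $s_{j}:=\lambda_{0}+\dots+\lambda_{j-1}$ and $w_{j}:=W_{j}(y,s_{j})$. Define $z=\Phi(y,\lambda)$ by
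\[
z:=\beta_{j}(w_{j},w_{j+1})\quad\text{on }I_{j},\qquad j\ge1 .
\]
By Lemma 2.a),
\begin{equation}\label{junction}
z=w_{j+1}\quad\text{on }[N_{j+1}-1,\,N_{j+1}+1],
\end{equation}
so $z$ is a path. Its restriction to $I_{j}$ depends continuously on $(y,\lambda_{0},\dots,\lambda_{j})$, so $\Phi$ is continuous. If $\lambda=0$, then $w_{j}=w_{j+1}=y$ on $I_{j}$ by Lemma 3.b), and Lemma 2.b) gives a).

To prove b), let $J\ge0$ be the least index with $\lambda_{J}=\infty$. For $j>J$ we have $w_{j}=o$. Hence $z=o$ on $[N_{J+1},\infty)$, and $z$ is ahead at every $j>J$. It remains to show that
\begin{equation}\label{goal}
D(z,t)<\epsilon_{j}\qquad\text{for }1\le j\le J,\ \ t\in I_{j}.
\end{equation}
We may assume $J\ge1$. Then $y\in V_{J}$, so $y$ is on schedule up to $N_{J+3}$. Thus Lemma 3.c) is available for $w_{1},\dots,w_{J}$, and its conclusion is trivially true for $w_{J+1}=o$. Fix $j\le J$.

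\emph{Claim: $z$ is an $\epsilon_{j}$-orbit on $I_{j}$.} We distinguish three cases.

\noindent 1st case: $\lambda_{j}>0$. Then $y$ is ahead at $j$, so $D(y,t)<\epsilon_{j+1}$ for $N_{j}\le t\le N_{J+3}$. By Lemma 3.c), with $a=N_{j}$ and $i=j+1$, both $w_{j}$ and $w_{j+1}$ are $\epsilon_{j+1}$-orbits on $I_{j}$. The claim follows from (\ref{loss}).

\noindent 2nd case: $s_{j}\ge T_{j}$. Then $\min(s_{j},S_{j})$ and $\min(s_{j+1},S_{j+1})$ are both at least $T_{j}=N_{j+1}-N_{j}$. By Lemma 3.c), with $a=N_{j+1}$ and $i=j+1$, both $w_{j}$ and $w_{j+1}$ are again $\epsilon_{j+1}$-orbits on $I_{j}$, and (\ref{loss}) applies.

\noindent 3rd case: $\lambda_{j}=0$ and $s_{j}<T_{j}$. Put $s:=s_{j}=s_{j+1}$. By Lemma 3.b), $w_{j}=w_{j+1}=\sigma_{s}y$ on $I_{j}$, and so $z=\sigma_{s}y$ there. For $t\in I_{j}$ we have $N_{j}\le t+s\le N_{j+2}$, hence $D(y,t+s)<\epsilon_{j}$. This proves the claim.

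The claim is (\ref{goal}) for $t\le N_{j+1}-1$. For $N_{j+1}-1\le t\le N_{j+1}$, (\ref{junction}) gives $D(z,t)=D(w_{j+1},t)$. This is less than $\epsilon_{j}$ by Lemma 3.c), with $a=N_{j}$ and $i=j$. \fin

\medskip
The last lemma is needed only in section 7. We regard $\Sp$ as the group of unit quaternions, with the Euclidean distance. The \emph{Hopf flow} is left multiplication by $e^{\qi t}$, and its velocity at $z$ is $\qi z$.

\head{Lemma 5.} \emph{There is a constant $c\ge1$ with the following property. For every integer $m\ge2$ there is a smooth, surjective, null-homotopic map $h:\Sp\to\Sp$ such that}
\[
\big|dh_{z}(\qi z)-m\,\qi\,h(z)\big|\le c\qquad\text{\emph{for all }}z\in\Sp .
\]

The essential point is that $c$ does not depend on $m$. The proof is given in section 8.

\sect{6. the main theorem.}

\head{Theorem 3.} \emph{Suppose that $(K,\phi)$ has bridges. Then:}

\noindent 1)\quad \emph{$E$ is a separable, completely metrizable absolute retract. The shift $\sigma$ is a semiflow on $E$, with a strong global attractor on which it is conjugate to $\phi$.}

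\noindent 2)\quad \emph{Every infinite-dimensional Banach space, and its closed unit ball, carries a semiflow with a strong global attractor on which it is conjugate to $\phi$.}

\noindent 3)\quad \emph{Given positive numbers $r_{n}$, there are a compact set $Q\subset\ell^{2}$ and a continuous map $f$ of $\ell^{2}$ into its unit ball, with $\dist(f^{n}(x),Q)\le r_{n}$ for all $x$ and $n\ge1$, which has a strong global attractor on which it is conjugate to $\phi_{1}$.}

\medskip
\noindent\emph{Synopsis:} A) The schedule makes the set of orbits attract $E$ uniformly. B) A map into $E$ is first extended to a map into the linear space $\CC$, and the new values are then repaired with Lemma 4. Close to the original domain the repair takes place at late times, which is possible because paths in $E$ are ahead infinitely often. C) and D) The dynamics is transported to Banach spaces.

\medskip
\pf A) \emph{The attractor.} The set $E=\bigcap_{n}\bigcup_{j\ge n}V_{j}$ is a $G_{\delta}$ in $\CC$. So it is separable and completely metrizable. Let $y\in E$. Then
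\begin{equation}\label{sched}
D(y,t)<\epsilon_{j}\qquad\text{for all }j\ge1,\ \ t\ge N_{j}.
\end{equation}
If moreover $y\in V_{j}$, then $D(y,t)<\epsilon_{j+1}$ for all $t\ge N_{j}$. Both properties are inherited by $\sigma_{s}y$ for $s\ge0$. Hence $\sigma_{s}(E)\subset E$.

Let $A\subset E$ be the set of orbits. The map sending $k\in K$ to its orbit is a homeomorphism of $K$ onto $A$, and conjugates $\phi_{t}$ to $\sigma_{t}$. So $A$ is compact and $\sigma_{t}(A)=A$. Let $U$ be a neighbourhood of $A$ in $E$. By compactness there are an integer $T$ and an $\eta>0$ such that $U$ contains every $y\in E$ which is uniformly within $\eta$ of an orbit on $[0,T]$. Take $\delta$ from Lemma 1, and $j$ with $\epsilon_{j}\le\delta$. By (\ref{sched}), $\sigma_{s}(E)\subset U$ for all $s\ge N_{j}$.

\medskip
B) \emph{$E$ is an absolute retract.} Let $F$ be a nonvoid closed subset of a metric space $Y$, and let $g:F\to E$ be continuous. By Dugundji's Theorem, $g$ has a continuous extension $G:Y\to\CC$. Put $\rho(p):=\min\{1,\dist(p,F)\}$. Let $v_{0}:=1$, and for $j\ge1$ let $v_{j}:\CC\to[0,1]$ be a continuous function which is positive exactly on $V_{j}$. For $p\in Y\setminus F$ and $j\ge0$ define
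\[
\mu_{j}(p):=2^{-j}\,v_{j}(G(p))\,\rho(p)^{1/(j+1)},\qquad\mu(p):=\max_{j\ge0}\mu_{j}(p).
\]
Since $\mu_{0}>0$ and $\mu_{j}\le2^{-j}$, the maximum is attained, and $\mu$ is positive and continuous on $Y\setminus F$. Put
\[
\lambda_{j}:=\frac{\mu_{j}}{\mu-\mu_{j}}\in[0,\infty]\quad\text{on }Y\setminus F,\qquad\quad\lambda_{j}:=0\quad\text{on }F .
\]

\emph{Claim: each $\lambda_{j}$ is continuous on $Y$.} This is clear on the open set $Y\setminus F$. Let $q\in F$. Since $g(q)\in E$, there is an $l>j$ with $g(q)\in V_{l}$. As $p\in Y\setminus F$ tends to $q$, we have $v_{l}(G(p))\to v_{l}(g(q))>0$, and therefore
\[
\frac{\mu_{j}(p)}{\mu(p)}\le\frac{\mu_{j}(p)}{\mu_{l}(p)}\le\frac{2^{\,l-j}}{v_{l}(G(p))}\;\rho(p)^{\frac{1}{j+1}-\frac{1}{l+1}}\longrightarrow0 .
\]
Thus $\lambda_{j}(p)\to0$, and the claim holds.

The map $\bar g(p):=\Phi(G(p),\lambda(p))$ is therefore continuous on $Y$. It equals $g$ on $F$, by Lemma 4.a). Let $p\notin F$. Then $\lambda_{j}(p)=\infty$ for an index $j$ at which the maximum is attained. Also, for $j\ge1$, $\lambda_{j}(p)>0$ implies $G(p)\in V_{j}$. By Lemma 4.b), $\bar g(p)\in E$. This completes the proof of 1).

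\medskip
C) \emph{Proof of 2).} Let $X$ be an infinite-dimensional Banach space, $X_{0}$ a separable infinite-dimensional closed subspace, and $B^{\circ}$ the open unit ball of $X$. By the results quoted in section 2,
\[
X\approx\ell^{2}\times X/X_{0}\approx E\times\ell^{2}\times X/X_{0}\approx E\times X\approx E\times B^{\circ}.
\]
On $E\times B^{\circ}$, the semiflow $(y,x)\mapsto(\sigma_{t}y,\,e^{-t}x)$ has the strong global attractor $A\times\{0\}$. Transport it by a homeomorphism to $X$, or to the closed unit ball of $X$.

\medskip
D) \emph{Proof of 3).} Give $E$ a compatible metric bounded by $1$, and let
\[
d_{n}:=\sup\{\dist(y,A):\ y\in\sigma_{n}(E)\}.
\]
By A), $d_{n}\to0$. The function
\[
\psi(u):=\min\Big\{\frac u2,\ \inf_{n\ge1}\Big(\frac{r_{n}}{2}+\max\{u-d_{n},0\}\Big)\Big\},\qquad0\le u\le1,
\]
is continuous and nondecreasing, vanishes only at $0$, and satisfies $\psi(d_{n})\le r_{n}/2$. Put $w(y):=\psi(\dist(y,A))\le1/2$.

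Let $\iota_{0}$ be an embedding of $E$ in a Hilbert cube $Q_{0}$ contained in the ball of radius $1/2$ of $\ell^{2}$. Let $\iota_{1}$ be a closed embedding of $E$ in the closed unit ball of $\ell^{2}$. It exists because that ball is homeomorphic to $E\times\ell^{2}$. Define
\[
\iota(y):=\big(\iota_{0}(y),\ w(y)\,\iota_{1}(y),\ w(y)\big)\ \in\ \ell^{2}\oplus\ell^{2}\oplus\R\cong\ell^{2}.
\]
This is a continuous injection into the unit ball. Suppose that $\iota(y_{n})$ converges. If $\lim w(y_{n})>0$, then $\iota_{1}(y_{n})$ converges, and so does $y_{n}$. If $\lim w(y_{n})=0$, then $\dist(y_{n},A)\to0$, and a subsequence of $(y_{n})$ converges. Hence $\iota$ is a closed embedding.

By B) there is a continuous $R:\ell^{2}\to E$ with $R\circ\iota=\mathrm{id}$. Let $f:=\iota\circ\sigma_{1}\circ R$. Then $f^{n}=\iota\circ\sigma_{n}\circ R$, so $\iota(A)$ is a strong global attractor of $f$, on which $f$ is conjugate to $\phi_{1}$. Finally, with $Q:=Q_{0}\times\{0\}\times\{0\}$, we have $\dist(f^{n}(x),Q)\le\sqrt2\,\psi(d_{n})\le r_{n}$. \fin

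\sect{7. an aperiodic flow with bridges.}

\head{Proposition.} \emph{There is a flow with bridges and without periodic points, on a continuum of covering dimension at most $3$.}

\pf \emph{The tower.} We choose integers $m_{j}\ge2$ recursively, and let $h_{j}$ be the map given by Lemma 5 for $m=m_{j}$. Put
\[
\omega_{1}:=1,\qquad\omega_{j+1}:=\omega_{j}/m_{j},\qquad\eta_{0}:=1,\qquad\eta_{j}:=2c\,\omega_{j+1}\quad(j\ge1).
\]
For $i\le j$ write $h_{i,j}:=h_{i}\circ\dots\circ h_{j-1}$, with $h_{j,j}=\mathrm{id}$. Let $L_{j}\ge1$ be a common Lipschitz constant of the maps $h_{i,j}$, $i\le j$. The numbers $L_{j}$, $\omega_{j}$ and $\eta_{j-1}$ are fixed before $m_{j}$ is chosen. So we can take $m_{j}$ large enough that
\begin{equation}\label{choice}
L_{j}\,\eta_{j}\le\min\{2^{-j},\ \omega_{j}/2,\ \eta_{j-1}/2\}.
\end{equation}
Let $H$ be the separable Banach space of quaternion sequences with finite norm $\|z\|:=\sum_{j\ge1}2^{-j}|z_{j}|$, and let
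\[
K:=\{z\in H:\ z_{j}\in\Sp\ \text{ and }\ z_{j}=h_{j}(z_{j+1})\ \text{ for all }j\}.
\]
As an inverse limit of $3$-spheres, $K$ is a continuum of dimension at most $3$. The maps $h_{j}$ are onto, so each projection $z\mapsto z_{j}$ maps $K$ onto $\Sp$.

\medskip
\emph{The flow.} Let $\Sigma_{j}$ be the set of curves $x:\R\to\Sp$ for which $t\mapsto e^{-\qi\omega_{j}t}x(t)$ is $\eta_{j}$-Lipschitz. Equivalently, $x$ is Lipschitz and $|x'-\omega_{j}\qi x|\le\eta_{j}$ almost everywhere. This set is invariant under time translations, and is compact for locally uniform convergence. If $x\in\Sigma_{j+1}$, then Lemma 5 and (\ref{choice}) give, almost everywhere,
\begin{align*}
\big|(h_{j}\circ x)'-\omega_{j}\,\qi\,h_{j}(x)\big|
&\le\big|dh_{j}(x'-\omega_{j+1}\qi x)\big|+\omega_{j+1}\big|dh_{j}(\qi x)-m_{j}\,\qi\,h_{j}(x)\big|\\
&\le L_{j+1}\eta_{j+1}+c\,\omega_{j+1}\ \le\ \eta_{j}.
\end{align*}
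So $h_{j}\circ x\in\Sigma_{j}$. Time translation is a flow on the compact space
\[
\Sigma:=\Big\{(x_{j})\in\prod_{j}\Sigma_{j}:\ x_{j}=h_{j}\circ x_{j+1}\ \text{ for all }j\Big\}.
\]

\emph{Claim 1: evaluation at time $0$ is a homeomorphism of $\Sigma$ onto $K$.} It is continuous. If $x,\tilde x\in\Sigma$ agree at time $0$, then $|x_{n}(t)-\tilde x_{n}(t)|\le2\eta_{n}|t|$. Hence $|x_{j}(t)-\tilde x_{j}(t)|\le2L_{n}\eta_{n}|t|$ for all $n\ge j$, and $x=\tilde x$ by (\ref{choice}).

Now let $z\in K$. For each $n$, consider the sequences $(x_{j})\in\prod_{j}\Sigma_{j}$ with $x_{n}(0)=z_{n}$ and $x_{j}=h_{j}\circ x_{j+1}$ for $j<n$. They form a compact set, which is nonvoid because we may take $x_{n}(t)=e^{\qi\omega_{n}t}z_{n}$. These sets decrease with $n$. A point of their intersection is an element of $\Sigma$ with value $z$ at time $0$. The claim is proved.

We thus obtain a flow $\phi$ on $K$ such that
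\begin{equation}\label{drift}
\big|(\phi_{t}z)_{j}-e^{\qi\omega_{j}t}z_{j}\big|\le\eta_{j}|t|\qquad\text{for all }z\in K,\ t\in\R,\ j\ge1 .
\end{equation}

\emph{Claim 2: $\phi$ has no periodic point.} If $\phi_{\tau}z=z$ with $\tau>0$, then (\ref{drift}) and (\ref{choice}) give $|e^{\qi\omega_{j}\tau}-1|\le\omega_{j}\tau/2$ for all $j$. This is false for large $j$, since $\omega_{j}\to0$ and $|e^{\qi\vartheta}-1|\ge2\vartheta/\pi$ for $0<\vartheta\le\pi$.

\medskip
\emph{Claim 3: $(K,\phi)$ has bridges.} Given $\epsilon>0$, fix $j$ with $5\cdot2^{-j}<\epsilon$. Being null-homotopic, $h_{j}$ extends to a continuous map $\hat h$ from the closed unit ball of the quaternions to $\Sp$. For $a,a'\in\Sp$ and $0\le\vartheta\le1$ put
\[
\Gamma(a,a',\vartheta):=h_{j}(a)^{-1}\,\hat h\big((1-\vartheta)a+\vartheta a'\big)\ \in\Sp .
\]
Then
\[
\Gamma(a,a',0)=1,\qquad\Gamma(a,a',1)=h_{j}(a)^{-1}h_{j}(a'),\qquad\Gamma(a,a,\vartheta)=1 .
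\]
By uniform continuity, for every sufficiently large integer $T$, a change of at most $1/(T-2)$ in $\vartheta$ changes $\Gamma$ by at most $\eta_{j}$. Fix such a $T$. Let $\chi$ be equal to $0$ on $[0,1]$, equal to $1$ on $[T-1,T]$, and affine in between.

Given $k,k'\in K$, put $a:=(\phi_{T-1}k)_{j+1}$ and $a':=(\phi_{T-1}k')_{j+1}$. We define $y=b(k,k')$ by its coordinates:
\[
y_{j}(t):=\begin{cases}
(\phi_{t}k)_{j}\;\Gamma(a,a',\chi(t))&0\le t\le T-1,\\
(\phi_{t}k')_{j}&T-1\le t\le T,
\end{cases}
\]
\[
y_{i}:=h_{i,j}\circ y_{j}\quad(i<j),\qquad\quad y_{i}(t):=(1-\chi(t))(\phi_{t}k)_{i}+\chi(t)(\phi_{t}k')_{i}\quad(i>j).
\]
The two formulas for $y_{j}$ agree at $t=T-1$, where both give $h_{j}(a')$. The path $y$ depends continuously on $(k,k')$. It is the orbit of $k$ on $[0,1]$ and the orbit of $k'$ on $[T-1,T]$. If $k=k'$, it is the orbit of $k$ throughout.

It remains to estimate the defect. The factor $\Gamma$ acts on the right, so it commutes with the Hopf flow and preserves distances. Hence (\ref{drift}) gives
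\[
\big|y_{j}(t+s)-e^{\qi\omega_{j}s}y_{j}(t)\big|\le\eta_{j}s+\eta_{j}
\]
when $0\le s\le1$ and $[t,t+s]\subset[0,T-1]$. When $[t,t+s]\subset[T-1,T]$, the same difference is at most $\eta_{j}s$. Splitting at $T-1$ if necessary, we get the bound $2\eta_{j}$ whenever $0\le t\le T-1$ and $0\le s\le1$.

Fix such a $t$, and choose $z\in K$ with $z_{j}=y_{j}(t)$. By (\ref{drift}), $|y_{j}(t+s)-(\phi_{s}z)_{j}|\le3\eta_{j}$ for $0\le s\le1$. So the $i$-th coordinates of $y(t+s)$ and $\phi_{s}z$ differ by at most $3L_{j}\eta_{j}\le3\cdot2^{-j}$ for $i\le j$. For $i>j$ they differ by at most $2$. Therefore
\[
D(y,t)\le3\cdot2^{-j}+2\sum_{i>j}2^{-i}=5\cdot2^{-j}<\epsilon .
\]
This proves Claim 3 and the Proposition. \fin

\medskip
\noindent\emph{Proof of Theorems 1 and 2.} Apply parts 2) and 3) of Theorem 3 to the flow $(K,\phi)$ of the Proposition. In both cases the strong global attractor is homeomorphic to $K$, and it contains every periodic point. A periodic point of the semiflow, or of the map $f$, would therefore give a periodic point of $\phi$, and there is none. \fin

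\sect{8. proof of lemma 5.}

We multiply a map that carries the Hopf flow exactly to its $m$-fold speed-up by a second map, which cancels its degree and varies slowly along the Hopf circles.

Write $z=z_{1}+z_{2}\qj$ with $z_{1},z_{2}\in\mathbb{C}$, and define a smooth map $p:\Sp\to\Sp$ by
\[
p(z):=\frac{z_{1}^{m}+z_{2}^{m}\,\qj}{|z_{1}^{m}+z_{2}^{m}\,\qj|}.
\]
It satisfies $p(e^{\qi t}z)=e^{\qi mt}p(z)$. Where $z_{1}z_{2}\ne0$ we use the coordinates
\[
z_{1}=\cos r\;e^{\qi\xi},\qquad z_{2}=\sin r\;e^{\qi(\xi+\gamma)},\qquad0<r<\pi/2,\quad\xi,\gamma\in\R/2\pi\mathbb{Z}.
\]
In these coordinates the Hopf flow is the translation of $\xi$, and $p$ is the map
\[
(r,\gamma,\xi)\longmapsto\big(\arctan(\tan^{m}r),\ m\gamma,\ m\xi\big).
\]
Let $O\subset\Sp$ be the open set of points with $z_{1}z_{2}\ne0$ and $\pi<\gamma<2\pi$. It is the product of a rectangle in the $(r,\gamma)$-plane with the $\xi$-circle. Since $m\ge2$, the angle $m\gamma$ takes every value as $\gamma$ runs through $[0,\pi]$. Moreover $p$ maps each of the circles $z_{1}=0$ and $z_{2}=0$ onto itself. Hence
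\begin{equation}\label{onto}
p(\Sp\setminus O)=\Sp .
\end{equation}

Fix, independently of $m$, a smooth map $\kappa:\R^{2}\times(\R/2\pi\mathbb{Z})\to\Sp$ which is equal to $1$ outside a small closed ball contained in $(0,1)^{2}\times(\R/2\pi\mathbb{Z})$, and which has degree one on that ball relative to its boundary. Put
\[
c:=\max\{1,\ \sup|\partial\kappa/\partial\xi|\}.
\]
Choose $|\deg p|$ disjoint closed rectangles $P_{l}$ inside $(0,\pi/2)\times(\pi,2\pi)$, and affine bijections $\pi_{l}:P_{l}\to[0,1]^{2}$. Define
\[
q(r,\gamma,\xi):=\kappa(\pi_{l}(r,\gamma),\xi)\quad\text{if }(r,\gamma)\in P_{l},\qquad\quad q:=1\quad\text{elsewhere on }\Sp .
\]
The map $q$ is smooth. Each $P_{l}$ contributes $+1$ or $-1$ to its degree, according to the orientation of $\pi_{l}$. We choose these orientations so that $\deg q=-\deg p$. The rescalings $\pi_{l}$ do not involve $\xi$, so $|dq_{z}(\qi z)|\le c$ for all $z$, however many rectangles are used.

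Let $h(z):=p(z)\,q(z)$. Pointwise multiplication in the group $\Sp$ induces the addition of $\pi_{3}(\Sp)=\mathbb{Z}$. Thus $h$ has degree zero, and is null-homotopic. Outside $O$ we have $h=p$, so $h$ is surjective by (\ref{onto}). Finally, differentiating the identity $h(e^{\qi t}z)=e^{\qi mt}p(z)\,q(e^{\qi t}z)$ at $t=0$ gives
\[
dh_{z}(\qi z)-m\,\qi\,h(z)=p(z)\,dq_{z}(\qi z),
\]
and the right-hand side has modulus at most $c$. \fin

\end{document}
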